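\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem*{theoremu}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{definitionu}{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bF}{\mathbf F}
\newcommand{\bE}{\mathbf E}
\newcommand{\cur}[1]{\mathcal{#1}}
\newcommand{\lser}[1]{(\!(#1)\!)}
\newcommand{\pow}[1]{\llbracket #1\rrbracket}
\newcommand{\ek}{\cur E_K}
\newcommand{\ekd}{\cur E_K^\dagger}
\newcommand{\pn}{(\varphi,\nabla)}
\newcommand{\rig}{\mathrm{rig}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Isom}{\mathrm{Isom}}
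\newcommand{\Car}{\mathsf C}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fa}{\mathfrak a}

\title[Reconstruction of curves from rigid fundamental groups]{Rigid fundamental groups and the reconstruction of curves over positive characteristic local fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lazda showed that the unipotent rigid fundamental group of a semistable curve over $k\lser t$, a non-abelian $\pn$-module over the bounded Robba ring, detects good reduction. I prove that it determines the pointed curve itself, up to Frobenius twist, unless the pointed curve is isotrivial. The metabelian quotient suffices, and for non-isotrivial curves every isomorphism between these quotients comes from geometry. There is no hypothesis on the reduction, on the characteristic, or on the perfect field $k$.
\end{abstract}

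\maketitle
\tableofcontents

\section*{Introduction}

Let $k$ be a perfect field of characteristic $p>0$, and put $F=k\lser t$ and $K=W(k)[1/p]$. The $p$-adic invariants of varieties over $F$ are $\pn$-modules, that is, vector spaces with compatible Frobenius and connection, over the bounded Robba ring $\ekd$ or its completion $\ek$. In \cite{Laz16}, Lazda attached to a pointed variety $(X,x)$ a pro-unipotent group $\pi_1^\rig(X/\ekd,x)$ in this category. His main theorem is that a regular stable curve of genus at least $2$ over $k\pow t$ is smooth exactly when the group of its generic fibre is non-singular, meaning that it extends over $t=0$. The quotient by the fourth term of the lower central series already decides this.

That theorem is the equicharacteristic counterpart of criteria of Oda \cite{Oda95} and of Andreatta, Iovita and Kim \cite{AIK15}. The latter has since been given an algebraic proof \cite{CDPS} and a base point free form \cite{Dua26}. Going beyond good reduction, Betts and Dogra \cite{BD19} recover the metrised reduction graph of a curve over a $p$-adic field from its $\ell$-adic unipotent fundamental groupoid. They also point out that an $\ell$-adic fundamental group cannot determine a curve over a local field, being locally constant in families. The purpose of this article is to show that Lazda's group does determine the curve.

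\begin{definitionu}
A \emph{pointed curve} $(X,x)$ is a smooth, proper, geometrically connected curve of genus $g\geq2$ with a rational point. Its \emph{Frobenius twists} are the base changes $(X,x)^{(p^n)}$, $n\geq0$. A curve, or a pointed curve, is \emph{isotrivial} if over an algebraic closure of the ground field it descends to $\bar k$. Write $\Pi(X,x)$ for the maximal metabelian quotient of $\pi_1^\rig(X/\ekd,x)$.
\end{definitionu}

\begin{theoremu}[\ref{main}]
Let $(X,x)$ and $(Y,y)$ be pointed curves over $F$, with $(X,x)$ not isotrivial. Their rigid fundamental groups are isomorphic as non-abelian $\pn$-modules if and only if one of the pointed curves is a Frobenius twist of the other. The same holds for the quotients $\Pi$. If $X$ itself is not isotrivial, every isomorphism $\Pi(X,x)\cong\Pi(Y,y)$ is induced by a unique isomorphism between the perfections of the pointed curves.
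\end{theoremu}

Neither the Frobenius twists nor the isotrivial exception can be removed (\S\ref{twists}). A stable curve which is not smooth has non-isotrivial generic fibre. So whenever Lazda's criterion reports bad reduction, the group determines the whole stable model up to Frobenius twist: its dual graph, the moduli of its components and nodes, and the way they are smoothed to all orders in $t$. The theorem applies equally to curves with good reduction and to curves without semistable reduction. Its proof uses the whole metabelian quotient, and I do not claim a uniform bound on the nilpotency class needed (see Remark \ref{depth}).

The statement is modelled on the anabelian theorems of Mochizuki \cite{Moc99} over $p$-adic fields and of Stix \cite{Sti02} over finitely generated fields of characteristic $p$. Those concern \'etale fundamental groups and use their finite quotients, which a unipotent group does not have. Nor is there an isogeny theorem over $F$: as Tate curves show, $H^1_\rig$ does not determine an abelian variety up to isogeny.

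The proof goes as follows. The group $\Pi(X,x)$ computes the cohomology of the rank one crystals on $X$ in a formal neighbourhood of the trivial one (\S\ref{universal}). An isomorphism of groups thus gives a formal isomorphism between two such families, with no control on denominators. From it I extract a morphism converging on the open unit polydisc (\S\ref{convergence}), and from the boundary behaviour of that morphism a linear relation modulo $p$ between $p$-curvatures (\S\ref{reduction}). By Katz's formula \cite{Kat72} these $p$-curvatures are Kodaira--Spencer maps, which are algebraic on the Jacobians. Such a relation forces the two curves to have the same image in a common abelian variety (\S\S\ref{cartier}--\ref{ks}).

This last step rests on Raynaud's theta divisor \cite{Ray82} and on the generic vanishing theory of Hacon--Patakfalvi \cite{HP16} and Baudin \cite{Bau25}, used in the way that Loeser and Sabbah \cite{LS91} use the Mellin transform. Non-abelian versions of Katz's formula are known, see for example \cite{LL26}, but only rank one coefficients are needed here.

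\subsection*{Notations and conventions}

Frobenius always means the $p$-power Frobenius; in the notation of \cite{Laz16}, $q=p$ and $K=K_0$. Let $\bF$ be a separable closure of $\bar k\lser t$ and $\Omega$ its perfect closure, which is algebraically closed. Let $\cur O$ be the Cohen ring of $\bF$, with Frobenius $\sigma(t)=t^p$ and derivation $\partial=d/dt$. The operators $\partial^n/n!$ preserve $\cur O$. Put $\bE=\cur O[1/p]\supset\ek$ and $W=W(\Omega)\supset\cur O$. A $\pn$-module over $\bE$ is the same as an $F$-isocrystal on $\mathrm{Spec}(\bF)$, so the choices of $t$ and $\sigma$ are immaterial. On its base change to $W[1/p]$ I write $\tau=\varphi^{-1}$, and slopes always refer to $\tau$. For a curve $X$, I write $J$ for $\mathrm{Pic}^0$, $J^\vee$ for the Albanese variety, $\omega$ for the canonical sheaf, and $H_1$ for the dual of $H^1_\rig$. The slopes of $H_1$ lie in $[0,1]$.

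\section{Pointed curves and their Frobenius twists}\label{twists}

The scheme of isomorphisms between two pointed curves over a field is finite \'etale \cite[Theorem 1.11]{DM69}. Its points are therefore unchanged by a purely inseparable extension, or by twisting both curves. So any isomorphism of perfections $(X,x)^{\rm perf}\to(Y,y)^{\rm perf}$ over $F$ comes from an $F$-isomorphism $(X,x)^{(p^a)}\cong(Y,y)^{(p^b)}$ with $\min(a,b)=0$. Relative Frobenius induces an isomorphism of rigid fundamental groups, by bijectivity of their Frobenius structures. Hence so does any isomorphism of perfections.

\begin{theorem}\label{main}
Let $(X,x)$ and $(Y,y)$ be pointed curves over $F$, with $(X,x)$ not isotrivial. The following are equivalent:
\begin{enumerate}
\item $\pi_1^\rig(X/\ekd,x)\cong\pi_1^\rig(Y/\ekd,y)$ as non-abelian $\pn$-modules;
\item $\Pi(X,x)\otimes\ek\cong\Pi(Y,y)\otimes\ek$ as non-abelian $\pn$-modules;
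\item one of the pointed curves is $F$-isomorphic to a Frobenius twist of the other.
\end{enumerate}
If $X$ is not isotrivial, then the map
\[ \Isom_F\big((X,x)^{\rm perf},(Y,y)^{\rm perf}\big)\to\Isom_{\pn}\big(\Pi(X,x),\Pi(Y,y)\big) \]
is bijective.
\end{theorem}

The implications $(3)\Rightarrow(1)\Rightarrow(2)$ are now clear.

\begin{remark}
The hypothesis on $(X,x)$ cannot be dropped. For a pointed curve over $k=\bar{\mathbb F}_p$, Frobenius weights split the lower central series, so the group depends only on $H^1$ with its cup product (see \cite[\S4]{CL18}). All constant ordinary pointed curves of genus $g$ over $k\lser t$ therefore have isomorphic groups.
\end{remark}

From now on curves are over $\bF$. Let $\fg$ be the Lie algebra of $\Pi(X,x)$ over $\bE$. I need the following property of the $\pn$-structure: if $E$ is a relatively unipotent $F$-isocrystal on $X$, then the action of the fundamental group on $x^*E$ respects $\varphi$ and $\nabla$. This comes from the universal objects $W_n$ of \cite[\S5]{Laz16}. Their fibres $x^*W_n$ are the truncations of the enveloping algebra, and act by composition on $x^*E=H^0(\cur Hom(W_n,E))$.

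Let
\[ \kappa\in H^1(X,\omega^{-1}(-x))=H^0(X,\omega^2(x))^\vee \]
be the Kodaira--Spencer class of $\partial$, and call $(X,x)$ \emph{minimal} if $\kappa\neq0$. The pointed curve comes from an $\bF$-point of an \'etale chart of the moduli stack over $\mathbb F_p$, and $\kappa=0$ exactly when the coordinates of that point lie in $\bF^p$. Since $\bigcap_n\bF^{p^n}=\bar k$, a non-isotrivial pointed curve is a Frobenius twist of a unique minimal one. In the same way a non-isotrivial unpointed curve is $X=X_\flat^{(p^m)}$, where $X_\flat$ has non-zero class $\kappa_\flat\in H^0(\omega^2)^\vee$. Note that $m$ can be positive even when $(X,x)$ is minimal.

\section{Difference modules attached to Cartier crystals}\label{cartier}

A \emph{Cartier module} on a variety over $\Omega$ is a coherent sheaf $M$ with an additive operator satisfying $\Car(h^pm)=h\Car(m)$. \emph{Cartier crystals} form the quotient of this category by the nilpotent objects. They have finite length, and the chain $\Car^nM$ stabilises \cite{BB11}. Subcrystals are therefore represented by submodules $N$ with $\Car N=N$.

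Let $Z$ be an abelian variety over $\Omega$. The formula $\tau(h)=([p]^*h)^{1/p}$ defines a flat endomorphism of the scheme $Z$, and an automorphism of the field $\cur K=\varinjlim(\Omega(Z),\tau)$. A \emph{difference module} is a finite dimensional $\cur K$-vector space with a bijective $\tau$-semilinear operator, again written $\tau$. The generic point of $Z$ gives a rigidified line bundle $L$ on $Z^\vee_{\cur K}$ with $(\Fr\otimes\tau^{-1})^*L=L$. So for a Cartier module $M$ on $Z^\vee$, the operator $\Car\otimes\tau$ acts on $H^i(M\otimes L)$. Let $\Gamma(M)$ be the largest subspace of $H^0(M\otimes L)$ on which it is bijective.

The next result is a generic form of Baudin's equivalence \cite[Theorem 3.2.1]{Bau25}.

\begin{proposition}\label{fm}
The functor $\Gamma$ from Cartier crystals to difference modules is exact, and every difference submodule of $\Gamma(M)$ is $\Gamma(N)$ for some subcrystal $N$. If $S$ is simple and $\Gamma(S)$ is a non-zero subquotient of $\Gamma(M)$, then $S$ is a composition factor of $M$.
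\end{proposition}

\begin{proof}
Let $\mathbb S(M)$ be the derived dual of the Fourier--Mukai transform of $M$. By \cite{Muk81}, $\mathbb S$ is an anti-equivalence of bounded derived categories carrying $\Fr_*$ to $\tau^*$. Hacon and Patakfalvi prove that for a Cartier module $M$ and $i\neq0$, the map $\cur H^i\mathbb SM\to\tau^{n*}\cur H^i\mathbb SM$ vanishes for large $n$ \cite[Corollary 3.1.4]{HP16}. At the generic point this says that $\tau$ is nilpotent on $H^i(M\otimes L)$ for $i>0$. Exactness follows.

Let $\cur N\subset\Gamma(M)$ be a submodule. It is defined over $\Omega(Z)$, since $\cur N=\tau^n\cur N$ for all $n$. Let $Q$ be the image of $\cur H^0\mathbb SM$ in the constant sheaf $\cur N^\vee$. As $\mathbb SM$ lies in degrees $\leq0$, there is a map $\mathbb SM\to Q$, compatible with the maps to $\tau^*\mathbb SM$ and $\tau^*Q$. Inverting $\mathbb S$ gives a complex $N^\bullet$ with a map $\Fr_*N^\bullet\to N^\bullet$, and a compatible map $N^\bullet\to M$ which induces the inclusion of $\cur N$ on $H^0(-\otimes L)$. Applying the nilpotence statement to the cohomology sheaves of $N^\bullet$ gives $\cur N=\Gamma(\cur H^0N^\bullet)$. Take for $N$ the image of $\cur H^0N^\bullet$ in $M$.

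In particular $\Gamma$ sends simple crystals to simple modules or to zero. In the last assertion, then, $\Gamma(S)\cong\Gamma(S')$ for a composition factor $S'$ of $M$. The graph of this isomorphism comes from a subcrystal of $S\oplus S'$, so $S\cong S'$.
\end{proof}

Call a surjection \emph{essential} if its restriction to every proper subobject fails to be surjective.

\begin{lemma}\label{push}
Let $\nu:Y\to Y'$ be a finite morphism of varieties.
\begin{enumerate}
\item Let $Y$ be smooth and irreducible, and $E$ a smooth divisor. A subcrystal of $\nu_*\omega_Y(E)$ of full rank at the generic point of $\nu(Y)$ contains $\nu_*\omega_Y$. If $\nu$ is generically injective, every non-zero subcrystal has full rank.
\item Let $\nu$ be an \'etale Galois cover followed by an injective morphism. Then $\nu_*$ preserves essential surjections. If $S$ is simple, every composition factor of $\nu_*S$ has support $\nu(\mathrm{Supp}\,S)$.
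\end{enumerate}
\end{lemma}

\begin{proof}
A submodule $N$ with $\Car N=N$ is stable under any function $h$ on $Y$ such that some $h^{p^n}$ comes from $Y'$, because $hN=\Car^n(h^{p^n}N)$. This proves the last claim of (1). It also shows that for injective $\nu$ the functor $\nu_*$ is bijective on subcrystals, which gives (2) in that case. For a Galois cover, $\nu^*$ is exact and faithful and $\nu^*\nu_*$ is the direct sum of the Galois conjugates. A direct sum of essential surjections is essential, so (2) follows.

A submodule of full rank contains a non-zero $\cur O_Y$-submodule. It then contains the sum of the images of this submodule under all $\Car^n$, which is again an $\cur O_Y$-module. This sum contains $\omega_Y$. Indeed, if $\eta$ generates $\omega_Y$ at a point and $h\neq0$, then for large $n$ the form $h\eta$ is part of a basis of $\Fr^n_*\omega_Y$ there, so by duality $\Car^n(h'h\eta)=\eta$ for some $h'$.
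\end{proof}

\section{The Kodaira--Spencer map at the generic line bundle}\label{ks}

Let $(X,x)$ be a pointed curve and $Z\to J_\Omega$ a surjection, with finite dual $\rho:J^\vee\to Z^\vee$. Lemma \ref{push}(2) applies to $\rho$. Let $C\subset Z^\vee$ be the image of $i(z)=\rho(z-x)$. The map $i$ is generically injective. Otherwise a non-zero point of $\ker\rho$ would stabilise the curve $X-x$, and hence the theta divisor. If $X$ has a hyperelliptic involution $\iota$, let $C^\iota$ be the image of $z\mapsto\rho(z-\iota z)$. It is a translate of $2C$ and is stable under $-1$. Otherwise put $C^\iota=\emptyset$.

\begin{lemma}\label{self}
If $C$ is a translate of $nC$ for some $n\geq2$, then $X$ is isotrivial.
\end{lemma}

\begin{proof}
The resulting self-map of $C$ has degree $n^2$. It is generically injective, by the above applied to $n\rho$. So the normalisation of $C$ is isomorphic to a proper Frobenius twist of itself.
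\end{proof}

Write $L$ also for $i^*L$, and put
\[ \Gamma^x=H^0(X_{\cur K},\omega(x)\otimes L),\qquad \Gamma^\pm=H^0(X_{\cur K},\omega\otimes L^{\pm1}). \]
These have dimensions $g$ and $g-1$. Raynaud's theorem \cite[Th\'eor\`eme 4.1.1]{Ray82} says that the sheaf of exact differentials has no cohomology after twisting by a generic line bundle of degree zero. So $\tau$ is bijective on these spaces, and they are the values of $\Gamma$ on $i_*\omega(x)$ and $(\pm i)_*\omega$. By Proposition \ref{fm} and Lemma \ref{push}, the modules $\Gamma^\pm$ are simple and not isomorphic to $\cur K$. Moreover the only proper non-zero submodule of $\Gamma^x$ is $\Gamma^+$, the kernel of $\res:\Gamma^x\to\cur K$.

Let $d:X^2\to J^\vee$ be the map $d(z,w)=z-w$. Put $E=\{x\}\times X$ and $M=d_*\omega_{X^2}(E)$. Then $\Gamma(\rho_*M)=\Gamma^x\otimes\Gamma^-$ and $\Gamma(\rho_*d_*\omega_{X^2})=\Gamma^+\otimes\Gamma^-$.

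\begin{proposition}\label{surface}
\begin{enumerate}
\item Every proper difference submodule of $\Gamma^x\otimes\Gamma^-$ lies in $\Gamma^+\otimes\Gamma^-$.
\item A composition factor of $\rho_*d_*\omega_{X^2}$ with one-dimensional support is supported on $C^\iota$.
\end{enumerate}
\end{proposition}

\begin{proof}
Over the complement of the origin, $d$ is finite. It is injective there if $X$ is not hyperelliptic. Otherwise its fibres are the orbits of $\epsilon(z,w)=(\iota w,\iota z)$, whose fixed points are the pairs $(z,\iota z)$. Now (2) follows from Lemma \ref{push}(2), applied first to $d$ away from the origin and the fixed curve, and then to $\rho$.

For (1) it suffices to prove that the residue map from $\rho_*M$ to the simple crystal $\rho_*d_*\omega_E$ is essential. By Lemma \ref{push}(2), I may take $Z=J$. Let $N\subset M$ surject onto $d_*\omega_E$.

I claim that $N$ has full generic rank. This is clear unless $X$ is hyperelliptic. In that case its generic stalk is a vector space over the field $\Omega(X^2)^\epsilon$, by the proof of Lemma \ref{push}. Suppose it is a line, and let $h\in\Omega(X^2)$ span its annihilator under the trace pairing. For $\eta$ in the line and $h'$ invariant,
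\[ \Car(h'\,\mathrm{Tr}(h^p\eta))=\mathrm{Tr}(h\,\Car(h'\eta))=0. \]
So $h^p$ also lies in the annihilator. Thus $h^{p-1}$ is invariant, $\epsilon^*h/h\in\mathbb F_p^\times$, and both lines are $\epsilon$-stable. Sections of $N$ therefore satisfy $\epsilon^*\eta=\pm\eta$. They are regular along $\epsilon E=X\times\{\iota x\}$, hence along $E$. This contradicts the choice of $N$ and proves the claim.

By Lemma \ref{push}(1), $M/N$ is now supported at the origin. If it is non-zero, it has the rank one crystal at the origin as a quotient. Applying $\Gamma$ gives a non-zero morphism $\Gamma^x\to(\Gamma^-)^\vee$. The only simple quotient of $\Gamma^x$ is $\cur K$, so $\Gamma^-\cong\cur K$, which is false.
\end{proof}

Define $\Psi:\Gamma^x\to(\Gamma^-)^\vee$ by $\langle\Psi a,b\rangle=\kappa(ab)$, and put $\Psi_n=\tau^n\Psi\tau^{-n}$ for $n\in\Z$. When $X=X_\flat^{(p^m)}$ is non-isotrivial, a variant is needed. If $m=0$, put $\Gamma^\sharp=\Gamma^x$ and $\Psi^\sharp=\Psi$. If $m>0$, then $\Psi$ kills $\Gamma^+$. The $m$-fold Cartier operator identifies the spaces $H^0(X_\flat,\omega\otimes\Fr^{m*}L^{\pm1})$ with $\Gamma^\pm$, so $\kappa_\flat$ defines a map $\Psi_\flat:\Gamma^+\to(\Gamma^-)^\vee$. In this case put
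\[ \Gamma^\sharp=(\Gamma^x/\Gamma^+)\oplus\Gamma^+,\qquad\Psi^\sharp=(\Psi,\Psi_\flat). \]
In both cases $\res:\Gamma^\sharp\to\cur K$ has kernel $\Gamma^+$.

\begin{lemma}\label{nondeg}
Let $(X,x)$ be minimal.
\begin{enumerate}
\item The span of the $\Psi_n$ contains the map $a\mapsto\res(a)v$ for every $v\in(\Gamma^-)^\vee$.
\item If $X$ is non-isotrivial, then for any $n_0$ the maps $\Psi^\sharp_n$ with $n\leq n_0$ have no common kernel.
\end{enumerate}
\end{lemma}

\begin{proof}
A general section $s$ of $\omega^2(x)$ has $\kappa(s)\neq0$. It has at least two distinct zeros, so its divisor contains a non-canonical divisor of degree $2g-2$. This factors $s$ as a section of $\omega(x)\otimes L_0$ times a section of $\omega\otimes L_0^{-1}$, with $L_0$ non-trivial. These spaces of sections form vector bundles on $J\setminus\{0\}$, so $\Psi\neq0$. The same argument with $\omega^2$ shows that $\Psi^\sharp$ is non-zero on $\Gamma^+$.

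The common kernel of the $\Psi_n$, viewed as functionals on $\Gamma^x\otimes\Gamma^-$, is thus a proper submodule. So Proposition \ref{surface}(1) gives (1). The span of the $\Psi_n^\sharp$ with $n\leq n_0$ is stable under $\tau^{-1}$, hence under $\tau$, so their common kernel is a submodule of $\Gamma^\sharp$. The simple submodules of $\Gamma^\sharp$ are $\Gamma^+$ and, if $m>0$, $\Gamma^x/\Gamma^+$. Neither is killed by $\Psi^\sharp$.
\end{proof}

\begin{proposition}\label{key}
Let $(X_1,x_1)$ and $(X_2,x_2)$ be minimal, with $X_2$ non-isotrivial, and let $Z$ surject onto $J_1$ and $J_2$. Suppose that over some extension field of $\cur K$ there are linear maps
\[ b':\Gamma_1^x\to\Gamma_2^\sharp,\qquad b'':(\Gamma_1^-)^\vee\to(\Gamma_2^-)^\vee, \]
not both zero, with $b''\Psi_{1,n}=\Psi^\sharp_{2,n}b'$ for all $n$. Then $C_1=C_2$ or $C_1=C_2^\iota$. If $\res\circ b'=0$, then $C_1=C_2^\iota$.
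\end{proposition}

\begin{proof}
By Lemma \ref{nondeg}(2), $b''\neq0$. Let
\[ \cur N\subset(\Gamma_1^x\otimes\Gamma_1^-)\oplus(\Gamma_2^\sharp\otimes\Gamma_2^-) \]
be the common kernel of the functionals $(\Psi_{1,n},-\Psi^\sharp_{2,n})$. It is a difference submodule. After extension of scalars it contains all pairs $(a\otimes{}^tb''\ell,\,b'a\otimes\ell)$. So its first projection is not contained in $\Gamma_1^+\otimes\Gamma_1^-$, and $\cur N$ surjects onto the simple module $\Gamma_1^-$ through the residue.

The intersection of $\cur N$ with the first summand is a proper submodule, as $\Psi_1\neq0$. It has zero residue by Proposition \ref{surface}(1). Hence $\Gamma_1^-$ is a subquotient of $\Gamma_2^\sharp\otimes\Gamma_2^-$, and so of $\Gamma_2^-$ or of $\Gamma_2^+\otimes\Gamma_2^-$. Comparing supports by Propositions \ref{fm} and \ref{surface}(2) gives $C_1=C_2$ or $C_1=C_2^\iota$ respectively. If $\res\circ b'=0$, the same argument works with $\Gamma_2^+$ in place of $\Gamma_2^\sharp$.
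\end{proof}

\section{Cohomology of the universal rank one crystal}\label{universal}

This section links $\fg$ with the maps $\Psi_n$. Let $P$ be an abelian variety over $\bF$, and put $G=\mu_{p^\infty}^f\times P[p^\infty]$, with formal group $\hat G$. Let $\mathbb E(G)$ be the product of $\hat{\mathbb G}_m^f$ with the formal completion of the universal vector extension of a lift of $P$ to $\cur O$. Write $A=\cur O\pow{y_1,\dots,y_h}$ for its ring of functions and $I=(y_1,\dots,y_h)$ for the augmentation ideal. The first $f$ variables are taken to be the standard coordinates $T_i$ of the torus. Put
\[ A_W=W\pow y,\qquad\hat A=\bE\pow y,\qquad\hat A_W=W[1/p]\pow y. \]
All these extensions of rings are flat, and the same decorations denote base change of modules.

The universal vector extension parametrises rank one crystals on $P^\vee$ \cite{MM74}. It therefore carries a connection and a horizontal Frobenius homomorphism, given by pulling back crystals. Its Lie algebra is the covariant Dieudonn\'e module. Give the torus the trivial connection and Frobenius. Then $\partial$ extends to a derivation of $A$ preserving $I$, and Frobenius gives a $\sigma^{-1}$-linear endomorphism $\tau$ of $A_W$. It preserves $I$, fixes the $T_i$, and is bijective on $\hat A_W$.

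Modulo $p$, the Frobenius pullback of a line bundle with connection depends only on the line bundle. So $\tau$ maps $A_W/p$ into the subring $\cur O(\hat G_\Omega)$, on which it is the injective map $a\mapsto([p]^*a)^{1/p}$. Thus $p$ generates a prime ideal of $\varinjlim(A_W,\tau)$. Let $\cur W$ be the $p$-adic completion of the localisation at this prime. It is a complete discrete valuation ring with uniformiser $p$ and automorphism $\tau$. Let $\cur F$ be its residue field, and $\fq$ the kernel of the map to $\cur F$ from $A_W$, or from $A$. Then $\tau(\fq)\subset pA_W$.

Now let $(X,x)$ be a pointed curve, and $\beta:G\to J[p^\infty]$ a homomorphism such that $\hat G$ has Zariski dense image in $J$. After multiplying $\beta$ by a power of $p$, which I do without further comment, it induces a homomorphism $\mathbb E(G)\to\mathbb E(J[p^\infty])$ \cite[IV.2.2]{Mes72}. This respects connection and Frobenius, as can be checked on Lie algebras. Choose a lift $(\tilde X,\tilde x)$ to $\cur O$. We obtain a line bundle with connection $\cur L$ on $\tilde X_A$, rigidified along $\tilde x$. Put
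\[ D=H^1\big(\tilde X_A,\ \cur L\to\cur L\otimes\omega(\tilde x)\big), \]
with residue map $\res:D\to A$.

The cohomology of this complex is computed by a complex $A\to A^{2g}$ in degrees $0$ and $1$. So $D$ commutes with base change. At any prime containing $p$ where the line bundle is non-trivial, such as $\fq$, the module $D$ is free of rank $2g-1$ and $\res$ is surjective. It has a Gauss--Manin connection $\nabla$ over $\partial$. Pullback and trace along Frobenius give linear maps
\[ \Phi:D_W\to\tau^*D_W,\qquad V:\tau^*D_W\to D_W,\qquad V\Phi=p. \]
Write $\tau$ for the semilinear endomorphism of $D_W$ given by $V$. The residue commutes with $\nabla$ and $\tau$. A horizontal $\hat A$-linear map which commutes with $\tau$ will be called a \emph{formal morphism}.

\begin{lemma}\label{alex}
Let $\fg$ act on $\hat A$ by multiplication through $\chi:\fg\to H_1\to(\mathrm{Lie}\,\mathbb E(G))^\vee[1/p]\subset\hat A$, the inclusion being given by the logarithm. Let $I_\fg$ be the augmentation ideal of the enveloping algebra. Then $\hat D=I_\fg\,\hat\otimes_{U\fg}\,\hat A$, compatibly with $\nabla$ and $\tau$, and $\res$ is the multiplication map.
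\end{lemma}

\begin{proof}
Each $\cur L/I^n$ is a relatively unipotent $F$-isocrystal. Its monodromy is additive for the group law of $\mathbb E(G)$ and tautological to first order, so is given by $\chi$. Let $E$ be the dual isocrystal. By Poincar\'e duality, $\hat D/I^n$ is dual to the relative cohomology $H^1(X,x;E)$, with $\tau$ the transpose of Frobenius and $\res$ the transpose of the coboundary map.

This group classifies extensions of the unit object by $E$ with a splitting at $x$, that is, cocycles with values in $x^*E$. These factor through $\fg$ because the action is abelian. The universal such extension has no automorphisms, so it inherits the structure of a relatively unipotent $F$-isocrystal. By the property recalled in \S\ref{twists}, the identification of $H^1(X,x;E)$ with $\Hom_{U\fg}(I_\fg,x^*E)$ therefore respects $\varphi$ and $\nabla$. Now dualise and pass to the limit.
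\end{proof}

Suppose that $\hat G_\Omega\to J_\Omega$ factors through a Zariski dense homomorphism to an abelian variety $Z$ over $J_\Omega$. Then $\cur K\subset\cur F$, compatibly with $\tau$.

\begin{lemma}\label{modp}
There is a decomposition $D\otimes\cur W=D'\oplus D''$, with $\tau$ bijective on $D'$ and $\tau/p$ bijective on $D''$. With these operators,
\[ D'/p=\Gamma^x\otimes\cur F,\qquad D''/p=(\Gamma^-)^\vee\otimes\cur F, \]
and $D''/p$ is the conjugate filtration of $D\otimes\cur F$. The operator $\nabla^p$ induces a linear endomorphism of $D\otimes\cur F$, which kills $D''/p$ and equals $\Psi_{-1}$ on $D'/p$ up to a universal sign.

If $X$ is non-isotrivial, there is a finite $\nabla$-stable $A$-module $D\subset D^\sharp\subset D[1/p]$, free at $\fq$, which has the same decomposition and $p$-curvature with $\Gamma^\sharp,\Psi^\sharp$ in place of $\Gamma^x,\Psi$.
\end{lemma}

\begin{proof}
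Over $\cur F$, the bundle $\cur L$ is $L$ with its canonical connection as a Frobenius pullback. The Hodge filtration of $D\otimes\cur F$ has subspace $\Gamma^x$ and quotient $H^1(L)=(\Gamma^-)^\vee$. Modulo $p$, the map $V$ is the projection to the quotient by the conjugate filtration, followed by the Cartier isomorphism onto the Hodge subspace. The map $\Phi$ is the projection to the Hodge quotient, followed by Frobenius onto the conjugate filtration. By Raynaud's theorem, $\tau$ is bijective on the Hodge subspace and $p\tau^{-1}$ is bijective on the Hodge quotient. Fitting's lemma gives the decomposition.

The operator $\nabla^p$ modulo $\fq$ is pulled back from the $p$-curvature of an algebraic family over $J^{(p)}$, namely the Frobenius pullbacks of line bundles with their canonical connections. Katz's theorem \cite[Theorem 3.2]{Kat72} says that the $p$-curvature of logarithmic de Rham cohomology kills the graded pieces of the conjugate filtration, and that the induced map between them is, up to sign, the Frobenius pullback of cup product with the Kodaira--Spencer class. Apply it to the cyclic \'etale covers of $X$ of degree prime to $p$, with the preimage of $x$ as boundary. This gives the required formula at a dense set of horizontal points of $J^{(p)}$, hence at the generic point.

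For the last statement, let $D_\flat$ be the first crystalline cohomology of $X_\flat$ with coefficients in $\Fr^{m*}\cur L$. Put $D^\sharp=D+p^{-m}\mathrm{Tr}(D_\flat)$. The trace is horizontal, and over $W$ it is the restriction of $V^m$ to the kernel of the residue on $\tau^{m*}D_W$. At $\fq$ its image contains $p^m\ker(\res)$. So $D^\sharp_\fq$ is an extension of $A_\fq$ by the free module $D_{\flat,\fq}$. With $D_0'=D'\cap\ker(\res)$, one finds
\[ D^\sharp\otimes\cur W=(D'+p^{-m}D'_0)\oplus D''. \]
The first summand reduces to $\Gamma^\sharp\otimes\cur F$. The $p$-curvature is computed on the images of $D$ and $D_\flat$ by Katz's theorem for $X$ and $X_\flat$.
\end{proof}

\section{Convergence of formal morphisms}\label{convergence}

Consider two pointed curves, with homomorphisms $\beta_1,\beta_2$ as above from the same $G$. In this section assume that $P$ has $p$-rank zero, that $(X_1,x_1)$ is minimal, and, if $f>0$, that $\beta_1$ is non-trivial on $\mu_{p^\infty}^f$.

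Let $\cur H$ be the quotient of $\Hom_A(D_1,D_2)[1/p]$ by its torsion. Call a formal morphism \emph{generically zero} if its image in $\hat{\cur H}$ vanishes. Formal morphisms are fixed by the semilinear operator
\[ \cur T(u)=p^{-1}V\circ\tau^*u\circ\Phi. \]
Let $\cur A\subset\hat A$ be the ring of series converging on the open unit polydisc, with Gauss norms $\|\cdot\|_r$ for $r<1$. An \emph{analytic morphism} is a horizontal, $\cur T$-fixed element of $\cur A\cur H\subset\hat{\cur H}$.

\begin{proposition}\label{conv}
\begin{enumerate}
\item If there is a formal morphism $u:\hat D_1\to\hat D_2$ which is not generically zero, then there is a non-zero analytic morphism $u'$. If $\res\circ u=0$, one can arrange that $\res\circ u'=0$.
\item If $f>0$ and $N$ is a $\pn$-module with positive slopes, every formal morphism $\hat D_1\to\hat D_2\otimes N$ is generically zero.
\end{enumerate}
\end{proposition}

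Choose a topological $\cur O$-basis of $W$ containing $1$, and let $\mathrm{pr}:W\to\cur O$ be the corresponding retraction.

\begin{proof}[Proof when $f=0$]
This is a version of Dwork's trick. The slopes of $I/I^2$ are positive, so $\tau^e(I)\subset pI+I^2$ for some $e$. It follows that $\|\tau^{en}y_i\|_r=O(|p|^n)$ for each $r<1$. Choose $u_0\in\cur H$ congruent to $u$ modulo $I^{e+1}$. Each application of $\cur T$ introduces at most one $p$ in the denominator. So the series
\[ u_0+\sum_{n\geq0}\cur T^n(\cur Tu_0-u_0) \]
converges for every $\|\cdot\|_r$, when expressed in fixed generators of $\cur H$. The same estimate shows that $u-\cur T^nu_0=\cur T^n(u-u_0)$ tends to zero modulo each power of $I$. So the sum is $u$, and applying $\mathrm{pr}$ to the coefficients gives $u\in\cur A\cur H$.
\end{proof}

When $f>0$, Frobenius does not contract the torus, and the connection has to be used. Put $\Lambda=\Z_p\pow T$ and $\hat\Lambda=\Q_p\pow T$. Let $\fa\subset A_W$ be the ideal generated by the variables coming from $P$. The operator $\tau$ is topologically nilpotent on $\fa$.

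\begin{lemma}\label{fixed}
Let $M$ be a finite $A_W$-module with a semilinear endomorphism $\tau$. Then $M=(M^\tau\hat\otimes_{\Z_p}W)\oplus M_{\rm nil}$, with $\tau$ topologically nilpotent on $M_{\rm nil}$. Moreover $M^\tau$ is finite over $\Lambda$, and $\hat M^\tau=M^\tau\otimes_\Lambda\hat\Lambda$.
\end{lemma}

\begin{proof}
Since $\Omega$ is algebraically closed, the decomposition holds functorially for modules of finite length, and hence in the limit. It is stable under the $T_i$, and $\fa M\subset M_{\rm nil}$. So $M^\tau/(p,T)=(M/(p,I))^\tau$, which is finite, and $(M/I^n)^\tau=M^\tau/(T)^n$. Now use Nakayama's lemma, invert $p$, and pass to the limit.
\end{proof}

\begin{proof}[Proof of Proposition \ref{conv} when $f>0$]
\emph{Step 1: a module on which $\cur T$ is integral.} Let $\cur N$ be the set of $b\in\cur H_W$ which are integral at the prime $(p)$ and map $D_1''$ into $D_2''$. It is a finite $A_W$-module, being contained in the double dual of $\Hom(D_1,D_2)_W$. Any $b\in\cur N$ is integral at $\fq$, and preserves the conjugate filtrations modulo $\fq$. Since $\tau(\fq)\subset(p)$, the map $\tau^*b$ preserves them modulo $p$. But modulo $p$, the map $\Phi$ lands in the conjugate filtration and $V$ kills it. So $\cur Tb$ is integral at $(p)$. Over $\cur W$ it equals $\tau b\tau^{-1}$, so $\cur T\cur N\subset\cur N$.

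\emph{Step 2: generators of $D_1''$.} The line bundle is non-trivial at the prime $(p,\fa)$, so $\res(D_{1,W})\not\subset(p,\fa)$. The residue maps the topologically nilpotent part into $\fa$. Hence by Lemma \ref{fixed} there is a $\tau$-fixed $\eta\in D_{1,W}$ with $\res(\eta)\in\Lambda\setminus p\Lambda$. Its image $\bar\eta$ over $\cur F$ lies in $D_1'/p$ and has non-zero residue.

Extend $\nabla$ to modules over $A_W$ and $\hat A_W$ coefficientwise in the chosen basis of $W$, and put $\theta=\nabla^p$. This operator commutes with $\Lambda$, with $\hat\Lambda$, and with formal morphisms. Modulo $p$ it is the $\Omega$-linear extension of the $\bF$-linear operator $\nabla^p$. So by Lemma \ref{modp}, the elements $(\tau/p)^n(\theta\eta)''$ of $D_1''$, for $n\in\Z$, reduce to $\pm\Psi_{1,n-1}\bar\eta$. By Lemma \ref{nondeg}(1) they generate $D_1''$.

\emph{Step 3: $u$ lies in $\hat{\cur N}$.} Let $\eta_1,\dots,\eta_s$ generate the fixed part of $D_{2,W}$. By Lemma \ref{fixed}, $u(\eta)=\sum c_j\eta_j$ with $c_j\in\hat\Lambda$. Applying $\tau^n\theta$ shows that $(u,c)$ solves the linear system
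\begin{equation}\label{system}
b(\tau^n\theta\eta)=\sum_jc_j\,\tau^n\theta\eta_j\qquad(n\geq0).
\end{equation}
This system is defined over the Noetherian ring $A_W$. By flatness, $(u,c)$ is an $\hat A_W$-linear combination of solutions $(b,c)$ over $A_W$.

Let $v=(\theta\eta,\theta\eta_1,\dots,\theta\eta_s)$. The $\cur W[1/p]$-span of the $\tau^nv$ is $\tau$-stable, so it is the sum of its parts of slopes $0$ and $1$. It therefore contains every $(\tau/p)^nv''$. So a solution of \eqref{system} over $A_W$ maps each $(\tau/p)^n(\theta\eta)''$ into $D_2''$, and lies in $\cur N$ by Step 2. Thus $u\in\hat{\cur N}$.

\emph{Step 4: conclusion.} Apply Lemma \ref{fixed} to $(\cur N,\cur T)$. After multiplying $u$ by a non-zero element of $\Lambda$, one can write $u=\sum\lambda_jb_j$, with $\lambda_j\in\hat\Lambda$ and with $b_j\in\cur N^{\cur T}$ linearly independent over $\Lambda$. Consider the $\Lambda$-linear map
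\[ \delta(b)=(b-\mathrm{pr}\,b,\ \nabla\mathrm{pr}\,b), \]
with a third component $\res\circ b$ added if $\res\circ u=0$. Then $\sum\lambda_j\delta(b_j)=0$.

The target of $\delta$ embeds in a finite free $A_W[1/p]$-module. Expand its coordinates in a topological $\Z_p$-basis of $W$ and in the monomials in the variables of $P$. This makes the $\delta(b_j)$ the rows of an infinite matrix over $\Lambda[1/p]$. They are dependent over $\hat\Lambda$, so all maximal minors vanish, and they are dependent over $\Lambda$. This gives a non-zero $u'\in\cur N^{\cur T}$ with $\delta(u')=0$, proving (1).

In (2), the module $\hat D_{2,W}\otimes N$ has no non-zero fixed elements, by Lemma \ref{fixed}. So $u(\eta)=0$, and the components of $u$ in a basis of $N$ solve \eqref{system} with $c=0$. Thus $u$ is a fixed element of $\hat{\cur N}\otimes N$, and vanishes by Lemma \ref{fixed} again.
\end{proof}

\section{Reduction modulo \texorpdfstring{$p$}{p} at the boundary}\label{reduction}

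An analytic morphism may be unbounded, so it cannot simply be reduced modulo $p$. I will rescale it and take a limit as the radius tends to $1$.

\begin{proposition}\label{bdry}
Let $(X_1,x_1)$ and $(X_2,x_2)$ be minimal, with $X_2$ non-isotrivial, and let $\beta_1,\beta_2$ factor through the same $Z$. If $u$ is a non-zero analytic morphism, there is a pair $(b',b'')$ as in Proposition \ref{key}. If $\res\circ u=0$, one can take $\res\circ b'=0$.
\end{proposition}

\begin{proof}
Choose bases of $D_{1,\fq}$ and $D^\sharp_{2,\fq}$. Let $U$ be the matrix of $u$, and let $\Theta_1,\Theta_2$ be the matrices giving $\nabla^p$ on the basis vectors. The entries of $U$ are elements of $\cur A$ divided by an element of $A\setminus\fq$. As $r\to1$, the norm of an element of $A_{W,\fq}$ tends to its $p$-adic Gauss norm, which is $1$ for a unit. I claim that for fixed $n\geq1$,
\begin{align}
\|\tau^{n+1}U\|_r&\leq(1+o(1))\,\|\tau^nU\|_r,\label{mono}\\
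\|\tau^n(\Theta_2U-U\Theta_1)\|_r&\leq(|p|+o(1))\,\|\tau^nU\|_r.\label{comm}
\end{align}
The first holds because $\tau(I)\subset I$, so that $\tau$ does not increase the norms of analytic functions.

For the second, horizontality and the Leibniz rule write $U\Theta_1-\Theta_2U$ as $\partial^pU$ plus $p$ times an $A_\fq$-linear expression in the $\partial^jU$. Up to the isometry $\sigma^{-n}$ on coefficients, $\tau^n$ is a horizontal map from $\hat A$ to its base change by $\sigma^n$. Since $p$ divides $\partial\sigma^n(t)$, the derivation on that base change is $\partial_0+p\partial_1$, where $\partial_0$ acts on coefficients and $\partial_1$ is an $\cur O$-linear derivation preserving $I$. Both have operator norm at most $1$, and $\partial_0^p$ has norm at most $|p|$. So this derivation has norm at most $1$, and its $p$th power has norm at most $|p|$. These bounds pass to quotients by the Leibniz rule, and give \eqref{comm}.

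Fix $r_j\to1$ and a non-principal ultrafilter on the positive integers. For a family $(a_{N,j})$ of quotients of analytic functions over $W[1/p]$, put
\[ |a|=\lim_N\lim_j\|a_{N,j}\|_{r_j}, \]
both limits being along the ultrafilter. The families of finite norm, modulo those of norm zero, form a valued field. Let $\mathbb K$ be its completion. The map $a\mapsto(\tau^Na)$ on $\varinjlim(A_W,\tau)$ extends to an isometric embedding $\cur W\to\mathbb K$.

Let $c_{N,j}$ be the inverse of an entry of $\tau^NU$ of largest $r_j$-norm. For $n\in\Z$ put $U_n=(c_{N,j}\tau^{N+n}U)$, so that $|U_0|=1$. Since $u$ commutes with $\tau$, the $U_n$ are the matrices of a single non-zero map $b:D_1\otimes\mathbb K\to D_2^\sharp\otimes\mathbb K$, in the images under $\tau^n$ of the chosen bases. Write $b=b^0+b^++b^-$, where $b^0$ respects the decompositions of Lemma \ref{modp}, $b^+$ maps the second summand to the first, and $b^-$ maps the first to the second.

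The translated bases span the lattices $D'\oplus p^nD''$. Identify these with $D'\oplus D''$ by dividing the second summand by $p^n$. Then $b$ becomes
\[ b_n=b^0+p^nb^++p^{-n}b^-, \]
and the matrices $\tau^n\Theta_i$ reduce, up to a common sign, to $\Psi_{1,n-1}$ and $\Psi^\sharp_{2,n-1}$. By \eqref{mono}, $|b_{n+1}|\leq|b_n|$ for all $n$, so $b^-=0$. By \eqref{comm}, after scaling $b_n$ to have norm $1$, its reduction intertwines these two operators.

If $b^+\neq0$, this reduction is the normalised reduction $\bar b^+$ for all $n\ll0$. Restricting to $D_1''/p$ gives $\Psi^\sharp_{2,n-1}\bar b^+=0$ for all such $n$, contrary to Lemma \ref{nondeg}(2). Hence $b_n=b^0$ for all $n$. The two blocks of its reduction, over the residue field of $\mathbb K$, are the required maps. The condition on residues passes to the limit.
\end{proof}

\section{Reconstruction of the curve}\label{recon}

\begin{proposition}\label{exist}
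Let $(X_1,x_1)$ and $(X_2,x_2)$ be pointed curves over $\bF$, not both isotrivial. An isomorphism $\alpha:\fg_1\to\fg_2$ respecting $\varphi$ and $\nabla$ canonically determines an isomorphism between their perfections.
\end{proposition}

The isomorphism will come from the following observation.

\begin{lemma}\label{end}
Let $Z\subset J_1\times J_2$ be an abelian subvariety over $\Omega$ which surjects onto both factors, and suppose that $C_1=C_2=C$. Then $C$ is smooth with $\mathrm{Pic}^0(C)=Z$, and the maps $(X_i,x_i)\to(C,0)$ are powers of relative Frobenius.
\end{lemma}

\begin{proof}
The maps from $X_i$ to the normalisation $\tilde C$ are generically injective, hence powers of Frobenius. The inclusion of $Z$ factors as $Z\to\mathrm{Pic}^0(\tilde C)\to J_1\times J_2$. So the first arrow is a closed immersion, and is an isomorphism because $\dim Z\geq g$. Thus $\tilde C\to Z^\vee$ is an Albanese map, and so an embedding.
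\end{proof}

\begin{proof}[Proof of Proposition \ref{exist}]
The crystalline Dieudonn\'e functor is fully faithful over a field with a finite $p$-basis \cite[Th\'eor\`eme 4.1.1]{BM90}. So $\alpha$ induces a quasi-isogeny $a:J_2[p^\infty]\to J_1[p^\infty]$. Up to exchanging the curves, there are three cases.

\emph{Case 1: $X_2$ and $(X_1,x_1)$ are non-isotrivial.} Replace both pointed curves by minimal ones. Let $f$ be their common $p$-rank, and let $P_i\subset J_i$ be the largest abelian subvariety of $p$-rank zero. Take $P=P_1\times P_2$. Let $\beta_2$ be the sum of the inclusions of $\mu_{p^\infty}^f$ and $P_2[p^\infty]$, and of $a^{-1}$ on $P_1[p^\infty]$. Put $\beta_1=a\beta_2$, and multiply both by a common power of $p$ to make them integral.

The Zariski closure $Z$ of the image of $\hat G_\Omega$ in $J_1\times J_2$ is an abelian subvariety depending only on $\alpha$. The quotient of $J_i$ by the image of $Z$ has $p$-rank zero, so $P_i$ surjects onto it, and it is trivial. Thus $Z$ surjects onto both factors.

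By Lemma \ref{alex}, $\alpha$ induces a formal isomorphism $\hat D_1\to\hat D_2$. Propositions \ref{conv}, \ref{bdry} and \ref{key} give $C_1=C_2$ or $C_1=C_2^\iota$. Suppose that $C_1\neq C_2$. Then both curves map generically injectively onto $C_2^\iota$, so $X_1$ is non-isotrivial. The same argument for $\alpha^{-1}$ gives $C_2=C_1^\iota$, which is a translate of $4C_2$. This contradicts Lemma \ref{self}. So $C_1=C_2$, and Lemma \ref{end} applies. By construction, the resulting isomorphism of perfections agrees with $a$ on the image of $\beta_2$.

\emph{Case 2: $X_2$ is non-isotrivial and $(X_1,x_1)$ is isotrivial.} This cannot occur. Indeed $\fg_2$ would be constant, hence isomorphic to its pullback by any automorphism $\gamma$ of $\bF/\bar k$. By Case 1, $X_2$ and $\gamma^*X_2$ would have isomorphic perfections. Let $j\notin\bar k$ be the value at $X_2$ of a function on an affine open subset of the coarse moduli scheme over $\mathbb F_p$. Then $\gamma(j)=j^{p^n}$ for some $n\in\Z$, and $n=0$ because $\gamma$ preserves every $\bF^{p^m}$. But $j$ lies in a finite extension $\bar k\lser s$ of $\bar k\lser t$, and is not fixed by all of the substitutions $s\mapsto cs$ with $c\in\bar k^\times$.

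\emph{Case 3: both $X_i$ are isotrivial.} Regard them as curves over $\bar k$. After replacing $t$ by a uniformiser of a finite separable extension, $x_i$ lies in $X_i(\bar k\pow t)$. Let $o_i$ be its value at $t=0$, and put $\xi_i=x_i-o_i$, a point of the formal group $\hat J_i^\vee$.

Let $\xi$ be a $\bar k\pow t$-point of a $p$-divisible formal group over $\bar k$. Pulling back de Rham classes along a lift $\tilde\xi$ gives a linear map $e(\xi)$ from the contravariant Dieudonn\'e module to $\bE/\partial\bE$. This is additive in $\xi$ and functorial in the group \cite[\S5]{Kat81}. It is also injective in $\xi$. Indeed, if $e(\xi)=0$, then $d\log\tilde\xi$ has a primitive over $\bE$. As the $\partial^n/n!$ preserve $\cur O$, the Taylor coefficients of $\log\tilde\xi$ are then bounded. So $p^N\tilde\xi=\exp(p^N\log\tilde\xi)$ vanishes modulo $p$ for large $N$, and $\xi=0$.

The connection on $\fg_i$ is the pullback along $x_i$ of the adjoint of the universal unipotent connection. So its two-step quotient is an extension of trivial connections with class $\pm\mathrm{ad}\,e(\xi_i)$. The map $\mathrm{ad}$ is injective on $H_1$ since $g\geq2$. Hence $\alpha$ carries $e(\xi_1)$ to $e(\xi_2)$. The quasi-isogeny $a$ is constant, being horizontal. For large $c$, the homomorphism
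\[ \lambda=(p^ca^\vee,-p^c):\hat J_1^\vee\times\hat J_2^\vee\to\hat J_2^\vee \]
therefore kills $(\xi_1,\xi_2)$. It is an isogeny on each factor, so both $\xi_i$ are non-zero.

Let $\Sigma\subset X_1\times X_2$ be the Zariski closure over $\bar k$ of $x=(x_1,x_2)$. An argument in the style of Ax \cite{Ax72} shows that it is a curve. Suppose that it is the whole surface. For $z\in\Sigma$, let $\mathfrak b_z$ be the ideal of the equations $\lambda(\,\cdot-z)=0$ in the completed local ring at $z$, taken over the residue field of $z$. For each $n$, the condition $\mathfrak m_z^n\subset\mathfrak b_z+\mathfrak m_z^{n+1}$ is open in $z$. It fails at the generic point, because the non-constant arc $h\mapsto x(t+h)$ satisfies the equations. So it fails everywhere. Thus for all closed points $z_1,z_2$, the formal branches $p^ca^\vee(X_1-z_1)$ and $p^c(X_2-z_2)$ coincide. The algebraic curve $p^c(X_2-z_2)$ is then independent of $z_2$, hence stable under all translations. This is absurd.

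Let $Z'\subset J_1^\vee\times J_2^\vee$ be the abelian subvariety generated by the curve $\Sigma-(o_1,o_2)$. For large $n$, the sum map from the $n$th power of the normalisation of $\Sigma$ to $Z'$ is dominant. By Zariski's subspace theorem it is injective on completed local rings. As $\lambda$ vanishes on the branch traced by $x$, it vanishes on $\hat Z'$. So $Z'$ meets each factor in a finite group. It surjects onto each factor, so $\hat Z'$ is the reduced kernel of $\lambda$, and $Z'$ depends only on $\alpha$.

Put $Z^\vee=(J_1^\vee\times J_2^\vee)/Z'$, with $\rho_1(v)=(v,0)$ and $\rho_2(v)=(0,-v)$. These maps are finite, and their duals embed $Z$ in $J_1\times J_2$. For $z\in\Sigma$ one has $\rho_1(z_1-x_1)=\rho_2(z_2-x_2)$. So $C_1=C_2$, and Lemma \ref{end} applies.
\end{proof}

\section{Rigidity of the metabelian quotient}

It remains to show that in Case 1 the geometric isomorphism induces $\alpha$. Composing $\alpha$ with its inverse reduces this to the following.

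\begin{proposition}\label{rigid}
Let $(X,x)$ be minimal, with $X$ non-isotrivial of $p$-rank $f$. Let $P\subset J$ be the largest abelian subvariety of $p$-rank zero. An automorphism $\alpha$ of $\fg$ which respects $\varphi$ and $\nabla$, and acts trivially on $G=\mu_{p^\infty}^f\times P[p^\infty]\subset J[p^\infty]$, is the identity.
\end{proposition}

\begin{proof}
Take for $\beta$ the inclusion, and $Z=J$. By Lemma \ref{alex}, $\alpha$ induces a formal automorphism $1+u$ of $\hat D$ with $\res\circ u=0$. If $u$ were not generically zero, Propositions \ref{conv}, \ref{bdry} and \ref{key} would give $C=C^\iota$, contrary to Lemma \ref{self}. So $u$ takes values in the torsion of $\hat D$.

The linear part of the presentation $\hat A\to\hat A^{2g}$ of $\hat D$ is the map $H_2\to H_1\otimes I/I^2$ dual to cup product. So the entries of the presentation generate $I$. If $\dim\hat A\geq2$, it follows that $\hat D$ is torsion free. Then $u=0$, and $\alpha$ is trivial on $\hat D/I=H_1$.

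Otherwise $f=1$ and $P=0$. The torsion is then a direct summand $H_2\otimes I/I^2$ killed by $I$, which is a line of slope $1$. So $\alpha$ is trivial on the parts of $H_1\otimes W$ of slope less than $1$, and these span a hyperplane. It is a symplectic similitude, since it preserves the kernel of the bracket on $\bigwedge^2H_1$. Its multiplier is $1$ as $g\geq2$, so it is also trivial on the line of slope $1$. Thus in both cases $\alpha$ is trivial on $H_1$.

Now let $\hat A_J=\widehat{\mathrm{Sym}}\,H_1$ and $\hat D_J$ be the objects of \S\ref{universal} for the whole of $J[p^\infty]$. By Lemma \ref{alex} and the Magnus embedding, $\fg$ injects into $\hat D_J$. So it suffices to show that the formal automorphism $1+u_J$ of $\hat D_J$ induced by $\alpha$ is trivial. We have $\hat A=\hat A_J/\mathfrak r$, where $\mathfrak r$ is generated by a submodule $N\subset H_1$ with positive slopes. The presentation of $\hat D_J$ stays injective modulo $\mathfrak r$, so
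\[ \mathfrak r^n\hat D_J/\mathfrak r^{n+1}\hat D_J=\hat D\otimes\mathrm{Sym}^nN. \]
Suppose that $u_J\neq0$. Its leading term is a non-zero formal morphism $u_n:\hat D\to\hat D\otimes\mathrm{Sym}^nN$ for some $n\geq0$.

The torsion of $\hat D$ injects into $H_1$, so $u_0=u=0$. Hence $n\geq1$. Then $N\neq0$, so $f>0$. By Proposition \ref{conv}(2), $u_n$ takes values in the torsion of its target. That torsion is killed by $I$ and has slopes greater than $1$, whereas $\hat D/I=H_1$ has slopes at most $1$. So $u_n=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\alpha$ be an isomorphism as in (2). Proposition \ref{exist} attaches to it an isomorphism of perfections over $\bF$. Being canonical, this is fixed by $\mathrm{Aut}(\bF/F)$, which surjects onto the absolute Galois group of $F$. The schemes of isomorphisms are finite \'etale, so it is defined over $F$. This proves (3).

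If $X$ is non-isotrivial, this isomorphism induces $\alpha$, by Proposition \ref{rigid}. It is the only one that does. Indeed, $X$ is not a proper Frobenius twist of itself, so every automorphism of its perfection comes from an automorphism of $X$, and these act faithfully on $H^1$.
\end{proof}

\begin{remark}\label{depth}
Two pointed curves as in Theorem \ref{main} which are not Frobenius twists are already distinguished by some nilpotent quotient of $\Pi$. The isomorphisms between the quotients of class $n$, if there are any, form a torsor under $G_n(\Q_p)$ for a linear algebraic group $G_n$. For $m\geq n\geq1$ the kernel of $G_m\to G_n$ is unipotent, so $G_m(\Q_p)$ surjects onto the rational points of the image. These images stabilise, so isomorphisms at all finite levels would give an isomorphism in the limit.
\end{remark}

\end{document}
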